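\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\RH}{\mathcal{RH}}
\newcommand{\dR}{\mathrm{dR}}
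\newcommand{\st}{\mathrm{st}}
\newcommand{\pst}{\mathrm{pst}}
\newcommand{\kbar}{\overline{k}}

\begin{document}

\title{Constancy of the semistable periods of a local system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shimizu proved that the generalized Hodge--Tate weights of a $p$-adic local system on a geometrically connected rigid analytic variety are constant. We show that much more is constant: after extension of scalars to $B_{\st}$, any two fibers become isomorphic as representations of an open subgroup of the Galois group. The local system is arbitrary, and the variety need not have a compactification. If no two weights differ by $1$, the fibers themselves are isomorphic on an open subgroup of inertia, and up to a finite extension of the base field this is the only constraint on them. The proof rests on an analogue, for families of bundles on the Fargues--Fontaine curve, of the theorem of Drinfeld and Kedlaya on gaps between slopes.
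\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a finite extension of $\Q_p$ with absolute Galois group $G_k$. The generalized Hodge--Tate weights, introduced by Sen \cite{Sen}, are the simplest invariants of a $p$-adic representation of $G_k$. They are also coarse: an $r$-dimensional representation typically moves in a family of dimension about $r^2[k:\Q_p]$, and its weights account for only $r[k:\Q_p]$ of the parameters.

A $\Q_p$-local system $\bL$ on a rigid analytic variety $X$ over $k$ gives, for each $x\in X(\kbar)$, a representation $\bL_x$ of an open subgroup of $G_k$. Suppose that $X$ is geometrically connected. Liu and Zhu \cite{LZ} proved that $\dim D_{\dR}(\bL_x)$ does not depend on $x$, and Shimizu \cite{Shi18} proved the same for the weights of $\bL_x$. This paper concerns the remaining parameters.

Let $V$ be a $p$-adic representation. Its set of weights is a disjoint union of maximal strings $\{\alpha,\alpha+1,\dots,\alpha+n\}$. Raising every weight to the top of its string produces a canonical Galois stable lattice $\Lambda(V)\subset V\otimes B_{\dR}^+$ (Definition~\ref{defn:canonical}). Our main result is the following.

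\begin{thm}[Theorem~\ref{thm:main}]\label{intro:main}
Let $X$ be a geometrically connected rigid analytic variety over $k$ and let $\bL$ be any $\Q_p$-local system on $X$. For all $x,y\in X(\kbar)$ there is a $B_{\st}$-linear isomorphism
\[
 \bL_x\otimes_{\Q_p}B_{\st}\cong \bL_y\otimes_{\Q_p}B_{\st}
\]
which commutes with an open subgroup of $G_k$ and carries $\Lambda(\bL_x)$ onto $\Lambda(\bL_y)$. Moreover, $D_{\pst}(\bL_x)$ and $D_{\pst}(\bL_y)$ have the same dimension and the same sum of Frobenius slopes.
\end{thm}

The Legendre family of elliptic curves shows that $B_{\st}$ cannot be replaced by $B_{\mathrm{cris}}$, and that the isomorphism cannot be required to commute with Frobenius. Kummer coverings show that one must pass to an open subgroup.

For most multisets of weights, Theorem~\ref{intro:main} determines exactly which representations can occur together in a geometric family.

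\begin{thm}[Theorem~\ref{thm:inertia}]\label{intro:inertia}
Let $V$ and $V'$ be $p$-adic representations of $G_k$, and assume that no two weights of $V$ differ by exactly $1$. The following are equivalent.
\begin{enumerate}
\item After a finite extension of $k$, $V$ and $V'$ are fibers of one local system on a geometrically connected rigid analytic variety.
\item $V$ and $V'$ are isomorphic on an open subgroup of the inertia group.
\end{enumerate}
\end{thm}

For arbitrary weights we obtain a new instance of ``Principle B''.

\begin{thm}[Theorem~\ref{thm:trianguline}]
In the situation of Theorem~\ref{intro:main}, if one fiber of $\bL$ is potentially trianguline, then every fiber is.
\end{thm}

We do not give a complete set of invariants when two weights differ by $1$. Theorem~\ref{intro:main} is then to be read together with Shimizu's theorem, which is used in the proof and which also fixes the multiplicities inside each string.

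The closest earlier work beyond \cite{LZ, Shi18} is that of Petrov \cite{Pet}. For local systems with a lattice on smooth algebraic varieties, and on Zariski open subsets of smooth proper rigid varieties, he showed that geometrically irreducible local systems are de Rham up to a twist, that the Galois action on the pro-algebraic fundamental group is de Rham, and that the Hodge--Tate property is rigid. Thus the principle that only the de Rham part of a representation can vary is due to him in that setting. His proofs use a comparison theorem on a compactification. They do not apply to a disc or an annulus, or to local systems without a lattice. The relative monodromy theorems of Shimizu \cite{Shi22}, Diao--Moon--Yao \cite{DMY} and Du \cite{Du} concern local systems that are de Rham to begin with.

Let us describe the proof. A family $\calE$ of vector bundles on the Fargues--Fontaine curve, parametrized by $X$, restricts at the point $\infty$ to an $\hat\calO_X$-module. We call $\calE$ \emph{horizontal} if this module comes from an analytic vector bundle on $X$. Let $\mu_1(z)\geq\dots\geq\mu_r(z)$ be the Harder--Narasimhan slopes of $\calE$ at a point $z$.

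\begin{thm}[Theorem~\ref{thm:slopes}]\label{intro:slopes}
There is a constant $c_r$ such that, for every horizontal bundle of rank $r$ on a connected smooth affinoid curve over $\C_p$, each $\mu_i$ varies by at most $c_r$. If $\mu_j-\mu_{j+1}\geq c_r$ at one point, then $\mu_1+\dots+\mu_j$ is constant.
\end{thm}

From $\bL$ we construct a decreasing sequence of horizontal bundles $\calE_n$ of the same rank, such that exactly $\dim D_{\pst}(\bL_x)$ of the slopes at $x$ stay bounded as $n\to\infty$. Theorem~\ref{intro:slopes} makes this number constant. A refinement of this argument, applied to $\Hom(\bL_x,\bL)$, gives Theorem~\ref{intro:main}.

Theorem~\ref{intro:slopes} is modeled on the theorem of Drinfeld and Kedlaya \cite{DK} for $F$-isocrystals. There every generic gap greater than $1$ persists; we make no attempt to optimize $c_r$. We borrow from Kramer-Miller \cite{KM} the idea that a large gap forces the coefficients of a destabilizing line to decay quickly, so that the connection on the line can be integrated. His argument ends with Kedlaya's full faithfulness theorem. That theorem is not available here, because Frobenius moves the points of the Fargues--Fontaine curve and our differential equations have no Frobenius structure individually. Instead, we show by a maximum principle that a line which does not overconverge has large coefficients at every scale, and by Dwork's construction of exponents \cite{Dw} that a solution of a solvable differential equation must skip some scales.

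Section~\ref{sec:ode} proves the statement on differential equations. Section~\ref{sec:decompletion} attaches differential equations to horizontal bundles. Theorem~\ref{intro:slopes} is proved in Section~\ref{sec:slopes} and Theorem~\ref{intro:main} in Section~\ref{sec:main}. Section~\ref{sec:applications} contains the applications.

\medskip
\noindent{\bf Conventions.}
Valuations satisfy $v(p)=1$. The valuation of a matrix is the minimum over its entries, and $m^+=\max(m,0)$. The symbol $\log_p$ is the real logarithm to base $p$. The representation $\Q_p(1)$ has weight $1$. We fix a Galois equivariant embedding $B_{\st}\subset B_{\dR}$. In Sections~\ref{sec:decompletion} and~\ref{sec:slopes}, points and neighborhoods are taken in the sense of Berkovich.

\section{Solutions of solvable differential equations}\label{sec:ode}

\subsection{Set-up}
Let $\Omega$ be a complete algebraically closed extension of $\Q_p$. For a series $f=\sum_{m\in\Z}f_mT^m$ over $\Omega$ and $\delta\geq0$, put
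\[
 v^\delta(f)=\inf_m\bigl(v(f_m)-\delta m^+\bigr),\qquad v(f)=v^0(f).
\]
For $\delta>0$, the series with $v^\delta(f)>-\infty$ form the ring $\calA^\delta_\Omega$ of bounded functions on the annulus $0<-v(T)<\delta$. Let $\calA_\Omega^\dagger=\bigcup_{\delta>0}\calA^\delta_\Omega$, and let $\calA_\Omega$ be its completion for $v$. The latter consists of the bounded series with $f_m\to0$ as $m\to+\infty$.

Let $\partial=T\,d/dT$. For $G\in M_r(\calA_\Omega)$ put $\nabla=\partial+G$. Let $Y_n$ be the matrix obtained by applying $\binom{\nabla}{n}$ to the standard basis, and let $Y(Z)=\sum Y_nZ^n$. Then
\[
 (1+Z)^\nabla f=Y(Z)\,f\bigl(T(1+Z)\bigr).
\]
Since $\binom\partial nT^m=\binom mnT^m$, the operator valuation of $\binom\nabla n$ satisfies
\begin{equation}\label{eq:Y}
 v(Y_n)\geq v\Bigl(\binom\nabla n\Bigr)\geq\min_{i\leq n}v(Y_i),
\end{equation}
and likewise for $v^\delta$. We call $G$ \emph{solvable} if $Y(Z)$ converges for $v(Z)>0$. This means that the connection is trivial on the generic open unit disc. So solvability is preserved by changes of basis, duals, tensor products and extensions.

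\begin{lem}\label{lem:binomial}
Let $A$ be a bounded operator on a $\Q_p$-Banach space and let $\lambda\geq0$. If $v(\binom An)\geq-\lambda$ for $n\leq p^j$, then $v(\binom An)\geq-\lambda-(\lambda+1)n/p^j$ for all $n$.
\end{lem}

\begin{proof}
Put $f_0=\binom{x}{p^j}$ and $f_{i+1}=(f_i^p-f_i)/p$. By induction $v(f_i(A))\geq1-p^i(\lambda+1)$. Write $n=n_0+\sum_i d_ip^{i+j}$ with $0\le n_0<p^j$ and $0\leq d_i<p$. The polynomial $\binom{x}{n_0}\prod f_i^{d_i}$ is integer valued of degree $n$, and its leading coefficient has valuation $-v(n!)$. Hence $\binom xn$ is a $\Z_p$-linear combination of such polynomials of degree at most $n$.
\end{proof}

We use two known results. Recall that the \emph{Robba condition} asks the intrinsic radius of convergence to be $1$ at every point of the skeleton of an annulus.

\begin{thm}\label{thm:known}
Let $G\in M_r(\calA_\Omega^\delta)$.
\begin{enumerate}
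\item \emph{(Kedlaya \cite[Theorem 3.8.21, Corollary 3.8.22]{Ked})} Suppose that the intrinsic radius of $\partial+G$ tends to $1$ as $v(T)\to0$. After decreasing $\delta$, there is a finite \'etale covering $\psi$, of some degree $d$, by an annulus $0<-v(S)<\delta/d$ with $v(\psi^*T)=d\,v(S)$, such that the pullback of $\partial+G$ satisfies the Robba condition.
\item \emph{(Dwork--Robba \cite[Chapter IV, \S3]{DGS})} If $\partial+G$ satisfies the Robba condition, then $v^\delta(Y_n)\geq-(r-1)\log_pn-O(1)$ for $n\ge1$.
\end{enumerate}
\end{thm}

Neither statement requires a Frobenius structure or a hypothesis on exponents.

\subsection{Skipped scales}

\begin{prop}\label{prop:skip}
For each $r$ there is a constant $c(r)>0$ with the following property. Let $G\in M_r(\calA_\Omega^\dagger)$ be solvable and let $s\in\calA_\Omega^r$ satisfy $\partial s+Gs=0$. Put $\tau(N)=\min\bigl(N,\inf_{m\geq N}v(s_m)\bigr)$. Then there are $\delta_1>0$ and infinitely many positive integers $N$ such that
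\[
 v(s_m)\geq\min\bigl(\delta_1m,\ \tau(N^2)-c(r)\log_pN\bigr)\quad\text{for all }m\geq N.
\]
\end{prop}

\begin{proof}
Replacing $G$ by $G\oplus(-\tr G)$, $s$ by $(s,0)$ and $r$ by $r+1$, we may assume that $\tr G=0$.

Given $\epsilon>0$, for large $j$ we have $v(Y_n)>-\epsilon p^j$ for all $n\leq p^j$. The same holds for $v^\delta$ when $\delta$ is small. By \eqref{eq:Y} and Lemma~\ref{lem:binomial}, $\liminf v^\delta(Y_n)/n\geq-\epsilon-p^{-j}$. So Theorem~\ref{thm:known}(1) applies. Write the covering annulus as $0<-v(S)<\delta$. The map $\psi^*\colon\calA_\Omega^{d\delta}\to\calA_\Omega^\delta$ is isometric, and the normalized trace is a bounded left inverse. The same is true for the valuation $v$, and both maps extend to $\calA_\Omega$. The vector $z=\psi^*s$ is horizontal for the pulled back connection, whose matrix is bounded and has trace zero.

Let $l$ be a large integer and $n=5^{r+1}l$. All implied constants below are independent of $l$. By Theorem~\ref{thm:known}(2), the series $\zeta^\nabla=\sum_i\binom\nabla i(\zeta-1)^i$ define an action of $\mu_{p^n}$ on the dual connection, semilinear for $S\mapsto\zeta S$, with $v^\delta(\zeta^\nabla)\geq-(r-1)n-O(1)$. Decompose each vector of the dual basis into eigenvectors and expand the determinant of the identity matrix accordingly. One of the resulting terms has a constant coefficient of valuation $\leq0$. We obtain a matrix $E$, whose rows are eigenvectors, such that
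\[
 v^\delta(E)\geq-rn-O(1),\qquad v(\Delta_0)\leq0\quad\text{for }\Delta=\det E.
\]
Since the trace of the connection is zero, $\Delta$ is an eigenfunction for $S\mapsto\zeta S$, and so it is a series in $S^{p^n}$. Since $z$ is horizontal, each of the $r$ entries of $Ez$ is also an eigenfunction. Hence at most $r$ exponents in $(0,p^n]$ occur in $Ez$.

Put $N_j=p^{5^jl}$ for $0\leq j\leq r+1$. Choose $j\leq r$ such that no exponent in $(N_j,N_{j+1}]$ occurs in $Ez$, and put $N=N_j^2$. Split $s$ into its parts of degree $<N^2$ and $\geq N^2$. The pullback of the first part has $v^\delta\geq-O(N^2)$, and $N_{j+1}=N^{5/2}$. Therefore, for large $l$ and every $f\in\calA_\Omega^\delta$,
\begin{equation}\label{eq:tail}
 v\bigl((fz)_m\bigr)\geq\tau(N^2)+v^\delta(f)\qquad(m>N_{j+1}).
\end{equation}
Thus $Ez$ is the sum of its part of degree $\leq N_j$, which has $v^\delta\geq-O(N_j)$, and a part with $v\geq\tau(N^2)-rn-O(1)$. Multiplying by the adjugate of $E$, we find that $f=\Delta z$ satisfies
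\begin{equation}\label{eq:split}
 v(f_m)\geq\min\bigl(\delta m^+-O(N_j),\ \tau(N^2)-r^2n-O(1)\bigr)\qquad(m\in\Z).
\end{equation}

We claim that $f=z$ also satisfies \eqref{eq:split}. This is clear for $m\leq0$, and follows from \eqref{eq:tail} for $m>N_{j+1}$. For the remaining $m$, write
\[
 \Delta_0z_m=(\Delta z)_m-\sum_{i\neq0}\Delta_{ip^n}z_{m-ip^n}.
\]
The terms with $i>0$ have valuation at least $\delta p^n-O(n)\geq N^2$. The terms with $i<0$ have valuation at least $\tau(N^2)-r^2n-O(1)$ by \eqref{eq:tail}. This proves the claim.

So $z=z'+z''$ with $v^\delta(z')\geq-O(\sqrt N)$ and $v(z'')\geq\tau(N^2)-r^2n-O(1)$. The normalized trace gives a decomposition of $s$ of the same kind. Since $n\leq5^{r+1}\log_pN$, the proposition follows.
\end{proof}

\section{Decompletion of horizontal bundles}\label{sec:decompletion}

\subsection{Set-up}
Let $C$ be a complete algebraically closed extension of $\Q_p$. Let $W=\Spa(R,R^+)$ be affinoid perfectoid over $C$, and let $I\subset(0,\infty)$ be a compact interval. We write $\bB_I(W)$ for the completion of the ring of Witt vectors of $R^{\flat+}$, with $p$ and $[p^\flat]$ inverted, for the valuations
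\[
 v_\rho\Bigl(\sum[c_j]p^j\Bigr)=\inf_j\bigl(j+\rho\,v(c_j)\bigr),\qquad\rho\in I.
\]
Here $v(p^\flat)=1$. The function $\rho\mapsto v_\rho(f)$ is continuous and concave, and $v_\rho(\varphi f)=v_{p\rho}(f)$. If $R$ is a field, $v_\rho$ is multiplicative. We put $v=\min_{\rho\in I}v_\rho$. Vector bundles on the relative Fargues--Fontaine curve are the same as $\varphi$-modules over these rings. See \cite[\S\S5--8]{KL}.

Let $X$ be a smooth affinoid curve over $C$. A \emph{Fargues--Fontaine bundle} $\calE$ on $X$ is a compatible family of such vector bundles for the affinoid perfectoid objects of the pro-\'etale site. At a point $z$ it has slopes $\mu_1(z)\geq\dots\geq\mu_r(z)$. The sums $\mu_1+\dots+\mu_j$ are upper semicontinuous, and the total degree is locally constant \cite[\S7.2, Theorem 7.4.5]{KL}.

\begin{defn}
We call $\calE$ \emph{horizontal} if $\calE|_\infty\cong\mathcal H\otimes_{\calO_X}\hat\calO_X$ for a vector bundle $\mathcal H$ on $X$.
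\end{defn}

This property is preserved by pullback, exterior powers and twists by $\calO(d)$. Until the end of Subsection~\ref{subsec:over}, we assume that $C$ is spherically complete with value group $\R$, so that every point of $X$ has type $1$ or $2$. We fix a horizontal bundle $\calE$ of rank $r$ and put
\[
 q=p^{r!},\quad\sigma=\varphi^{r!},\quad a=q^{-3},\quad I=[a,q^2a],\quad J=[a,qa].
\]
Then $\sigma$ maps $\bB_I$ to $\bB_J$. Every identity or estimate involving $\sigma$ or its matrix is understood over $J$. At a geometric point $\bar z$ above $z$, the classification of bundles \cite{FF} gives a basis $\bar e$ with
\[
 \sigma\bar e=\bar e\,b,\qquad b=\diag\bigl(q^{-\mu_1(z)},\dots,q^{-\mu_r(z)}\bigr).
\]

A \emph{toric chart} on an affinoid $U$ is a map $T$ to a closed annulus around $0$ that is a composite of rational embeddings and finite \'etale maps. Adjoining all $T^{1/p^n}$ gives an affinoid perfectoid $\Z_p$-cover $\widetilde U$. In $\bB_I(\widetilde U)$ we write $T$ for $[T^\flat]$. Let $\varepsilon=(1,\zeta_p,\zeta_{p^2},\dots)$ and $t=\log[\varepsilon]$. A generator $\gamma$ of the covering group and the map $\sigma$ act by
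\[
 \gamma T^m=[\varepsilon^m]T^m,\qquad\sigma T^m=T^{qm}\qquad(m\in\Z[1/p]).
\]

\begin{lem}\label{lem:basis}
Given $\bar z$ and $\kappa>0$, there is an \'etale neighborhood $U_0$ of $\bar z$ with the following property. For each affinoid $U\subset U_0$ containing $\bar z$ and each toric chart on $U$, the bundle $\calE$ has a basis $e$ over $\bB_I(\widetilde U)$ such that
\[
 \gamma e=e\,\Theta,\quad\sigma e=e\,\Phi,\quad v(\Theta-1)\geq\kappa,\quad v(\Phi-b)\geq\kappa,
\]
and such that $e(\bar z)=\bar e\,(1+M)$ with $v(M)\geq\kappa$.
\end{lem}

\begin{proof}
Fix a toric tower near $z$. The ring $\bB_I(\bar z)$ is the completed direct limit of the rings $\bB_I(W)$, where $W$ runs over the affinoid perfectoid \'etale neighborhoods of $\bar z$ in this tower. So $\bar e$ can be approximated by a basis $e'$ over some $W$, with Frobenius matrix as close to $b$ as we wish. Since $W$ comes from a finite level, a subgroup $p^n\Z_p$ acts on it. For large $n$ it acts on $e'$ by matrices as close to $1$ as we wish. Put $U_0=W/p^n\Z_p$.

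Consider the $p^n\Z_p$-cover $W\times_{U_0}\widetilde U\to\widetilde U$ of affinoid perfectoids. Its ring $\bB_I$ satisfies the first Tate--Sen axiom with an arbitrarily small constant. Indeed, if $\alpha$ has trace $1$ in a finite layer of the tilted cover, then for large $i$ the element $[\alpha^{1/p^i}]$ has valuation close to $0$, and its trace $\alpha'$ satisfies $v(\alpha'-1)>0$. By \cite[Corollaire 3.2.2]{BC} there is an invariant basis $e$ close to $e'$. It descends to $\widetilde U$. As $\gamma$ fixes $e'$, all the estimates follow.
\end{proof}

\subsection{The connection}
We now apply the Tate--Sen method in an explicit form; compare \cite{Ber02, CLWYZ}. Put $B_I=\bB_I(\Spa C)$. On the perfectoid cover of an annulus, a section of $\bB_I$ is a convergent series $\sum_{m\in\Z[1/p]}f_mT^m$ with $f_m\in B_I$. Its valuation $v_\rho$ at the point $-v(T)=w$ of the skeleton is $\inf_m(v_\rho(f_m)-\rho wm)$. We use three Banach rings of such series:
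\begin{itemize}
\item the ring $\widetilde\calA^{\circ}$ of sections on the circle $v(T)=0$;
\item the ring $\widetilde\calA^\delta$ of bounded sections on $0<-v(T)<\delta$, with the valuation $v^\delta(f)=\inf_{\rho,m}(v_\rho(f_m)-\rho\delta m^+)$;
\item the completion $\widetilde\calA$ of $\bigcup_{\delta>0}\widetilde\calA^\delta$ for the valuations $v_\rho(f)=\inf_mv_\rho(f_m)$.
\end{itemize}
We drop the tilde for the subrings of series with exponents in $\Z$, and we write $f^\perp$ for the part of $f$ with exponents outside $\Z$.

For $m\notin\Z$ we have $v(\varepsilon^m-1)\leq1$. Since $\rho<1$ on $I$, the dominant term of $[\varepsilon^m]-1$ is $[\varepsilon^m-1]$. So on series with no integral exponents, $\gamma-1$ has an inverse of valuation $\geq-1$.

\begin{lem}\label{lem:integral}
Let $u$ be a tuple in one of these rings, of valuation $\geq0$. Suppose that $\gamma u-u=R(u,\gamma u)$, where $R$ is a tuple of polynomials whose coefficients have integral exponents and valuation $\geq2$. Then $u^\perp=0$.
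\end{lem}

\begin{proof}
Put $u_0=u-u^\perp$. Then $(\gamma-1)u^\perp=\bigl(R(u,\gamma u)-R(u_0,\gamma u_0)\bigr)^\perp$, and so $v(u^\perp)\geq v(u^\perp)+1$.
\end{proof}

For homogeneous linear equations, the condition on the valuation of $u$ can be arranged by scaling.

\begin{prop}\label{prop:connection}
In Lemma~\ref{lem:basis}, suppose that $T$ identifies a subdomain of $U$ with the circle $v(T)=0$ or with the annulus $0<-v(T)<\delta$. If $\kappa$ is large, then after a change of basis close to $1$ over $\widetilde\calA^\circ$, respectively $\widetilde\calA^\delta$, the following hold.
\begin{enumerate}
\item The matrices $\Theta$ and $\Phi$ have integral exponents.
\item For a fixed large $l$, the operator $\nabla=\log(\gamma^{p^l})/(p^lt)$ is a connection $\partial+G$ over $\calA^\circ$, respectively $\calA^\delta$, and $\nabla\sigma=q\sigma\nabla$.
\end{enumerate}
As $\kappa\to\infty$, the change of basis and $\Theta$ tend to $1$, $\Phi$ tends to $b$ and $G$ tends to $0$, uniformly in $U$ and $\delta$.
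\end{prop}

\begin{proof}
Replacing $e$ by $e\,(1+(1-\gamma)^{-1}\Theta^\perp)$ raises the valuation of $\Theta^\perp$ by at least $\kappa-2$ and keeps that of $\Theta-1$ at least $\kappa$. Iterating, we reach $\Theta^\perp=0$. Lemma~\ref{lem:integral}, applied to $\Theta\gamma(\Phi)=\Phi\sigma(\Theta)$, gives $\Phi^\perp=0$.

Choose $l$ with $p^l\geq q^3$ and $v([\varepsilon]^{p^l}-1)\geq2$. Then $\log(\gamma^{p^l})$ converges on vectors with integral exponents, and it satisfies the Leibniz rule for $p^lt\partial$. We have to divide it by $t$.

The zeros of $t$ in the principal ideal domain $B_I$ are simple. They are the Frobenius translates of $\infty$ at which $[\varepsilon]$ takes the value $\zeta_{p^i}$ with $p^{-i}\in I$. Specialize all coefficients at one of them. Since $\calE$ is horizontal, the resulting module is generated by $\gamma$-invariant vectors. These have integral exponents, by the proof of Lemma~\ref{lem:integral}. Moreover $\gamma^{p^l}$ fixes every specialized series with integral exponents. Hence the specialized matrix of $\gamma^{p^l}$ fixes a set of generators, and is the identity. It follows that all coefficients of the matrix of $\log(\gamma^{p^l})$ lie in $tB_I$. Division by $t$ is bounded on this closed ideal, which gives $G$ and its estimate. The relation with $\sigma$ follows from $\sigma t=qt$.
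\end{proof}

\begin{prop}\label{prop:classical}
The slopes of $\calE$ are constant near every point $z$ of type $1$.
\end{prop}

\begin{proof}
In Lemma~\ref{lem:basis}, take for $U$ a small circle through $z$, with coordinate $T$ such that $T(z)=1$. Apply Proposition~\ref{prop:connection}, with $v(G)\geq0$. Let $M\in\GL_r(B_I[[T-1]])$ be the solution of $\partial M+GM=0$ with $M(1)=1$. Its $n$-th coefficient has valuation $\geq-v(n!)$, so it converges to an invertible matrix where $v(T-1)\geq2$. Since $\sigma$ preserves horizontal vectors, $\Phi\sigma(M)=M\Phi(1)$. So $\calE$ has the constant Frobenius matrix $\Phi(1)$ at all points of $\widetilde U$ where $T^\flat$ is close to $1$. These points cover a neighborhood of $z$.
\end{proof}

\section{Constancy of large gaps between slopes}\label{sec:slopes}

The key statement concerns points of type $2$. Put $g(r)=c(2r)+6$, with $c$ as in Proposition~\ref{prop:skip}.

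\begin{prop}\label{prop:branch}
Let $\eta$ be a point of type $2$ with $\mu_1(\eta)=0$ and $\mu_2(\eta)\leq-g(r)$. On any segment of $X$ starting at $\eta$, we have $\mu_1\geq0$ near $\eta$.
\end{prop}

The proof occupies the next three subsections. We write $g=g(r)$ and $g_i=-\mu_i(\eta)$.

\subsection{Solvability}
Take $U_0$ as in Lemma~\ref{lem:basis} for a geometric point above $\eta$, and lift $\eta$ and the beginning of the segment to $U_0$. The segment determines a point of the residue curve at $\eta$. Choose a function $T$ with $|T(\eta)|=1$ whose reduction has a simple pole there. This reduction is a separating element of the residue field. So $T$ is a toric chart on a small neighborhood $U$ of $\eta$, and $\eta$ has a single preimage $\tilde\eta\in\widetilde U$. Moreover, $T$ identifies an annulus in $U$ with $0<-v(T)<\delta$, in such a way that the segment starts along the skeleton. We apply Proposition~\ref{prop:connection}.

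The points of the skeleton tend to $\tilde\eta$ as $v(T)\to0$. By continuity of the valuations, the expansion of sections defined near $\tilde\eta$ extends to an isometric embedding $\bB_I(\tilde\eta)\to\widetilde\calA$ that commutes with $\gamma$ and $\sigma$.

The Harder--Narasimhan filtration at $\tilde\eta$ is stable under $\gamma$ and $\sigma$. Since $e$ is close to $\bar e$, each step is the graph of a small matrix. By Lemma~\ref{lem:integral} these matrices have entries in $\calA$. So we obtain a filtration of $\calA^r$ that is stable under $\sigma$ and $\gamma$, hence under $\nabla$. In particular, its first step is spanned by a column $(1,u)$, with $u=(u_2,\dots,u_r)\in\calA^{r-1}$. Renaming $\kappa$, we may assume that
\begin{equation}\label{eq:small}
 v^\delta(\Phi-b)\geq\kappa,\qquad v^\delta(G)\geq\kappa,\qquad v(u)\geq\kappa,
\end{equation}
where $\kappa$ is as large as we wish in terms of $p$ and $b$.

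The following lemma plays the role of Tsuzuki's theorem \cite{Tsu} on unit-root $F$-isocrystals.

\begin{lem}\label{lem:solvable}
For each $\rho\in I$, the matrix $G$ is solvable with respect to $v_\rho$.
\end{lem}

\begin{proof}
It suffices to treat a graded piece of the filtration. After dividing its Frobenius by a power of $p$, it is given by matrices $\Phi$ and $G$ over $\calA$ with $v(\Phi-1)>2$ and with $G$ as small as we wish. We show that $v(Y_n)\geq2$ for all $n\geq1$. For $\beta\geq0$, consider the condition
\begin{equation}\label{eq:beta}
 v_\rho(Y_n)+n\rho\beta\geq2\qquad(n\geq1,\ \rho\in I).
\end{equation}
It holds for $\beta=1$. Indeed, any fixed finite set of the $Y_n$ with $n\ge1$ is small when $G$ is, and Lemma~\ref{lem:binomial} with $\lambda=0$ and $p^{-j}\leq a/2$ covers $n\geq4/a$.

Let $\beta\le1$ be minimal with \eqref{eq:beta}, and suppose that $\beta>0$. Let $\Sigma_\rho$ be the set of $n$ for which equality holds at $\rho$. Choose $j$ with $p^ja\beta\geq2$. Lemma~\ref{lem:binomial} with $\lambda=p^j\rho\beta-2$ gives
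\[
 v_\rho(Y_n)+n\rho\beta\geq2+n/p^j-p^j.
\]
So the sets $\Sigma_\rho$ are finite, and by minimality of $\beta$ they are not all empty.

The relation $\nabla\sigma=q\sigma\nabla$ gives
\[
 Y(Z)\,\Phi\bigl(T(1+Z)\bigr)=\Phi\cdot\sum_n\sigma(Y_n)\bigl((1+Z)^q-1\bigr)^n.
\]
Let $\rho\in J$ and give $Z$ the valuation $\rho\beta$. As $q\rho\beta<1$, the unique dominant term of $(1+Z)^q-1$ is $Z^q$. Thus $Y(Z)\equiv\sum_n\sigma(Y_n)Z^{qn}$ modulo terms of valuation $>2$, and therefore
\[
 \Sigma_\rho=q\,\Sigma_{q\rho}\qquad(\rho\in J).
\]
In particular, $\Sigma_\rho\neq\emptyset$ for some interior point $\rho$ of $I$. A concave function that attains its minimum at an interior point is constant. So $\Sigma_\rho$ is the same set $\Sigma$ for all interior $\rho$, and $\Sigma=q\Sigma$. This is impossible for a finite nonempty set of positive integers. Hence $\beta=0$.
\end{proof}

\subsection{A maximum principle}
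We want to prove that $u$ has entries in $\calA^{\delta'}$ for some $\delta'>0$. Assume that it does not. Write $u_i=\sum u_{i,m}T^m$, and for $m\geq1$ and $\rho\in I$ put
\[
 \nu_i(m,\rho)=v_\rho(u_{i,m})+g_i\log_p(\rho/a).
\]
When finite, this is a \emph{strictly} concave function of $\rho$. We may assume that $g_i\log_p(q^2)\leq\kappa/3$ for all $i$. Define $F(x)=0$ for $x\leq0$, and
\[
 F(x)=\min\Bigl(\delta x,\ \min_{i,m,\rho}\nu_i(m,\rho)\max\bigl(1,x/(m\rho)\bigr)\Bigr)\qquad(x>0).
\]
The minimum is attained, because $u_{i,m}\to0$ as $m\to+\infty$. The function $F$ is nondecreasing, and $F(x)/x$ is nonincreasing for $x>0$. So $F$ is continuous and subadditive. We have $\nu_i(m,\rho)\geq F(m\rho)$, and hence
\begin{equation}\label{eq:u}
 v_\rho(u_{i,m})\geq F(m\rho)-\kappa/3\qquad(m\in\Z).
\end{equation}
Our assumption on $u$ therefore implies $F(x)/x\to0$ as $x\to\infty$. We call $(i,m,\rho)$ a \emph{contact} at $m\rho$ if $\nu_i(m,\rho)=F(m\rho)$.

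\begin{lem}\label{lem:contact}
There is a contact at every sufficiently large $x$. For large $x$, the function $F(x)-g\log_px$ is concave and nondecreasing.
\end{lem}

\begin{proof}
Put $E=\Phi-b$. Stability of the line under $\sigma$ says that
\[
 q^{g_i}\sigma(u_i)-u_i=u_i\Bigl(E_{11}+\sum_jE_{1j}\sigma(u_j)\Bigr)-E_{i1}-\sum_jE_{ij}\sigma(u_j).
\]
Let $\rho\in J$. The series $\sigma(u_j)$ also satisfy \eqref{eq:u}, and $v_\rho(E_m)\geq F(m\rho)+\kappa$ by \eqref{eq:small}. By subadditivity, the $m$-th coefficient of the right side has valuation at least $F(m\rho)+\kappa/3$. Comparing $m$-th coefficients on the left side, we see that $(i,m,\rho)$ is a contact if and only if $q\mid m$ and $(i,m/q,q\rho)$ is a contact. Thus every contact can be replaced by a contact at the same point with $\rho$ in the interior of $I$.

Let $x$ be so large that $F(x)<\delta x$. Let $(i,m,\rho)$ attain the minimum that defines $F(x)$, and put $y=m\rho$. Since $F(x)\leq F(y)\max(1,x/y)$, this triple is a contact at $y$, and we may assume that $\rho$ is interior. For all $\rho'\in I$ we have
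\[
 \nu_i(m,\rho')\geq F(x)\min(1,m\rho'/x),
\]
with equality at $\rho'=\rho$. If $y\neq x$, the right side is affine near $\rho$, which contradicts strict concavity. So $y=x$, and there is a contact at $x$.

Put $H(x)=F(x)-g\log_px$. For $x'$ near $x$ we have $H(x')\leq\nu_i(m,x'/m)-g\log_px'$, with equality at $x'=x$. The right side is concave because $g_i\geq g$. A continuous function that has a local supporting line from above at every point is concave. Finally, $H(x)\geq-g\log_px$, so the concave function $H$ cannot have a negative slope.
\end{proof}

\subsection{Overconvergence}\label{subsec:over}
We continue under the same assumption and derive a contradiction. For $c\in\{2,5\}$ put $F_c(x)=F(x)-c\log_p(x/a)$. By concavity, $(H(x)+A)/x$ is eventually nonincreasing for some constant $A$. Since $g>5$, there is $x_1\geq p^2a$ such that, on $[x_1,\infty)$, each $F_c$ is positive, nondecreasing and unbounded, and $F_c(x)/x$ is nonincreasing. Redefine $F_2$ to be linear on $[0,x_1]$ and zero for $x\leq0$. Then $F_2$ is subadditive and $F_2\leq F$.

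We have $\nabla(1,u)=\omega\cdot(1,u)$, where $\omega=G_{11}+\sum_jG_{1j}u_j$ satisfies $v_\rho(\omega_m)\geq F(m\rho)$. Put
\[
 \ell=\sum_{m>x_1/a}\frac{\omega_m}{m}T^m,\qquad h=\exp(-\ell),\qquad s=h\cdot(1,u).
\]
Since $v(m)\leq\log_pm$, we have $v_\rho(\ell_m)\geq F_2(m\rho)+2$. So $h$ is a unit of $\calA$ with $v(h-1)\geq1$, and
\begin{equation}\label{eq:h}
 v_\rho(h_m)\geq F_2(m\rho),\qquad v_\rho(s_m)\geq F_2(m\rho)-\kappa/3.
\end{equation}
The series $\omega'=\omega-\partial\ell$ has only finitely many positive exponents. So $G-\omega'$ has entries in $\calA^\delta$, and
\[
 \partial s+(G-\omega')s=0.
\]
The rank one connection $\partial+\omega'$ is isomorphic to the first graded piece of the filtration. By Lemma~\ref{lem:solvable} and its proof, $G-\omega'$ is solvable.

Embed $(B_I,v_\rho)$, for the two endpoints $\rho$ of $I$, isometrically into one field $\Omega$. Apply Proposition~\ref{prop:skip} to the direct sum of the two resulting equations. By \eqref{eq:h} and Lemma~\ref{lem:contact},
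\[
 \tau(N^2)\geq F_2(aN^2)-\kappa/3\geq F(N)+(g-4)\log_pN-O(1).
\]
Recall that $g=c(2r)+6$. We obtain $\delta_1>0$ and arbitrarily large $N$ with
\begin{equation}\label{eq:gain}
 v_\rho(s_m)\geq\min\bigl(\delta_1m,\ F(N)+\log_pN\bigr)\qquad(m\geq N).
\end{equation}
This holds at the endpoints of $I$, and so for all $\rho\in I$ by concavity.

Fix such an $N$, and let $(i,m_0,\rho)$ be a contact at $N$. Consider the subadditive function
\[
 \lambda(m)=\min\bigl(m^+F_2(N\rho)/N,\ F(N)+\log_pN\bigr).
\]
For large $N$ we have $F_2(N\rho)/N\leq\delta_1$. Using \eqref{eq:h} for $m\leq N$ and \eqref{eq:gain} for $m\geq N$, we get $v_\rho(h_m)\geq\lambda(m)$ and $v_\rho(s_m)\geq\lambda(m)-\kappa/3$ for all $m$. The first bound passes to $h^{-1}=\sum(1-h)^n$. So the second passes to $(1,u)=h^{-1}s$. Since $m_0=N/\rho$, this gives
\[
 F(N)=\nu_i(m_0,\rho)\geq\min\bigl(F_2(N\rho)/\rho,\ F(N)+\log_pN\bigr)-\kappa/3.
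\]
On the other hand, $a\leq\rho\leq1/2$, and so
\[
 \frac{F_2(N\rho)}{\rho}=\frac{F_5(N\rho)+3\log_p(N\rho/a)}{\rho}\geq F_5(N)+6\log_pN=F(N)+\log_pN-O(1).
\]
Thus $\log_pN$ is bounded, which is absurd.

\begin{proof}[Proof of Proposition~\ref{prop:branch}]
We have shown that $u$ has entries in some $\calA^{\delta'}$. So $(1,u)$ spans a $\sigma$-stable line at each geometric point over the segment near $\eta$, and the multiplier $\alpha$ of this line satisfies $v(\alpha-1)\geq2$. Because $H^1(\calO)=0$ on the curve with Frobenius $\sigma$, we can write $\log\alpha=(\sigma-1)f$. For large $n$, $\exp(p^nf)$ then trivializes the $p^n$-th power of the line. So the line has degree zero, and $\mu_1\geq0$.
\end{proof}

\subsection{Bounded variation of the slopes}
Now $C$ is any complete algebraically closed extension of $\Q_p$.

\begin{thm}\label{thm:slopes}
For each $r$ there is a constant $c_r$ with the following property. Let $\calE$ be a horizontal bundle of rank $r$ on a connected smooth affinoid curve $X$ over $C$.
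\begin{enumerate}
\item We have $|\mu_i(z)-\mu_i(z')|\leq c_r$ for all $i$ and all points $z,z'$.
\item If $\mu_j-\mu_{j+1}\geq c_r$ at one point, then $\mu_j>\mu_{j+1}$ everywhere and $\mu_1+\dots+\mu_j$ is constant. The steps of rank $j$ of the Harder--Narasimhan filtrations form a subbundle of $\calE$.
\end{enumerate}
\end{thm}

\begin{proof}
The last sentence of (2) follows from the first by \cite[Theorem 7.4.9]{KL}. For the rest we may enlarge $C$, so that the preceding results apply. Let $g$ be the maximum of the numbers $g(\binom rj)$.

Call two nonincreasing sequences $\mu,\mu'$ of length $n$ \emph{adjacent} if, after possibly interchanging them,
\[
 \mu'_1+\dots+\mu'_j\leq\mu_1+\dots+\mu_j\quad\text{for all }j,
\]
with equality when $j=n$ and when $\mu_j-\mu_{j+1}\geq g$. On a segment starting at any point $\eta$, the slopes at points near $\eta$ are adjacent to the slopes at $\eta$. For type $1$ this is Proposition~\ref{prop:classical}. For type $2$, the inequalities are semicontinuity, and the equalities follow from Proposition~\ref{prop:branch} applied to $\bigwedge^j\calE\otimes\calO(-\mu_1(\eta)-\dots-\mu_j(\eta))$. Since $X$ is arcwise connected, the slopes at any two points are joined by a finite chain of adjacent sequences.

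We prove (1) and (2) for such chains by induction on $n\le r$, with $c_1=0$. Adjacent sequences satisfy $|\mu_i-\mu'_i|\leq ng$: between two consecutive places of forced equality, the terms of $\mu'$ lie in the interval spanned by those of $\mu$. So if either sequence has a gap $\geq(2n+1)g$ at $j$, then their $j$-th partial sums agree, and cutting at $j$ gives two adjacent pairs.

Put $A=(2n+1)g+2c_{n-1}$. Suppose that a member of a chain has a gap $\geq A$ at $j$. Move away from this member one step at a time. As long as the gap at $j$ is at least $(2n+1)g$, cutting at $j$ gives two chains of shorter sequences up to the next member. By induction all terms then stay within $c_{n-1}$ of their initial values, and so the next gap is again at least $(2n+1)g$. Hence the $j$-th partial sum is constant on the whole chain, the gap stays positive, and all terms vary by at most $c_{n-1}$. If no member has a gap $\geq A$, then every term is within $nA$ of the common mean. So we may take $c_n=2nA$.
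\end{proof}

\section{Constancy of semistable periods}\label{sec:main}

\subsection{Lattices in a single representation}
Let $V$ be a $p$-adic representation of $G_k$. A \emph{lattice} is a $G_k$-stable $B_{\dR}^+$-lattice $\Lambda\subset V\otimes B_{\dR}$. Its \emph{weights} are the eigenvalues of the Sen operator of $\Lambda/t\Lambda$. Let $\calE(\Lambda)$ be the vector bundle on the Fargues--Fontaine curve obtained by gluing $V\otimes B_e$ and $\Lambda$, where $B_e=B_{\mathrm{cris}}^{\varphi=1}$.

\begin{defn}\label{defn:canonical}
Start with $\Lambda=V\otimes B_{\dR}^+$. Replace $\Lambda$ by the preimage of the sum of the generalized eigenspaces in $\Lambda/t\Lambda$ for those weights $\alpha$ such that $\alpha+1$ is not a weight. This keeps these weights and raises all the others by $1$. After finitely many repetitions the lattice stops changing. We call the result $\Lambda(V)$.
\end{defn}

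No two weights of $\Lambda(V)$ differ by $1$, and $\Lambda(V)$ is unchanged by a finite extension of $k$. The construction is a shearing transformation, in the spirit of Berger's $N_{\dR}$ \cite{Ber02}. Related lattices in families appear in \cite{Pet, GW}.

For any lattice $\Lambda$, let $D(\Lambda)$ be the largest subspace of $D_{\pst}(V)$ that is stable under $\varphi$ and $N$ and contained in $\Lambda$. For $D=D(\Lambda)$, let $\calE(D)$ be the bundle obtained by gluing $(D\otimes B_{\st})^{\varphi=1,N=0}$ and $D\otimes B_{\dR}^+$. It has rank $\dim D$, and its slopes are the negatives of the Frobenius slopes of $D$ \cite[Chapitre 10]{FF}. Put
\[
 \Lambda_\infty=\Lambda^{G_k}\otimes_kB_{\dR}^+\subset\Lambda,\qquad\Lambda_n=t^n\Lambda+\Lambda_\infty.
\]

\begin{lem}\label{lem:pointwise}
The bundle $\calE(D)$ is a subsheaf of $\calE(\Lambda_n)$ for every $n$. If $\mu$ is less than all its slopes, then for large $n$ it is the part of slope $\geq\mu$ in the Harder--Narasimhan filtration of $\calE(\Lambda_n)$.
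\end{lem}

\begin{proof}
By Galois descent, $D\otimes_{\Q_p^{\mathrm{ur}}}\kbar$ is a subspace of $\Lambda^{G_k}\otimes_k\kbar$. So $D\otimes B_{\dR}^+$ is a direct summand of $\Lambda_\infty$. This gives the first assertion.

The parts of slope $\geq\mu$ in the $\calE(\Lambda_n)$ form a decreasing sequence of sheaves containing $\calE(D)$. Their ranks stabilize and their degrees are bounded below. So the sequence stabilizes at a $G_k$-stable bundle $\calF$, whose completion at $\infty$ lies in $\bigcap\Lambda_n=\Lambda_\infty$. Hence $\calF$ is a de Rham $B$-pair. By \cite[Th\'eor\`eme 2.3.5]{Ber08} it is potentially semistable. So $D_{\pst}(\calF)$ is a $(\varphi,N)$-submodule of $D_{\pst}(V)$ of dimension $\operatorname{rank}\calF$. Its elements lie in $\Lambda_\infty[1/t]$ and are fixed by an open subgroup, so they lie in $\Lambda^{G_k}\otimes\kbar\subset\Lambda$. Therefore $D_{\pst}(\calF)=D$, and $\calF$ agrees with $\calE(D)$ away from $\infty$. They also agree at $\infty$, because $D\otimes B_{\dR}^+$ is saturated in $\Lambda_\infty$.
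\end{proof}

\subsection{Lattices in a family}
Let $X=\Spa(B,B^\circ)$ be a geometrically connected smooth affinoid curve over $k$ with a toric chart, and let $\bL$ be a local system of rank $r$ on $X$. Let $K$ be the completion of $k(\mu_{p^\infty})$. Put $\Gamma_k=\Gal(k(\mu_{p^\infty})/k)$, $B_K=B\hat\otimes_kK$ and $\mathcal B=B\hat\otimes_kB_{\dR}^+(K)$. We recall three facts.
\begin{itemize}
\item Liu and Zhu attach to $\bL$ a finite projective $\mathcal B$-module $\Fil^0\RH$ with an action of $\Gamma_k$, and an equivariant connection on $\RH=(\Fil^0\RH)[1/t]$ with $\nabla\Fil^0\RH\subset t^{-1}\Fil^0\RH\otimes\Omega^1_X$. This construction commutes with pullbacks, tensor products and duals. There is a horizontal isomorphism $\RH\otimes\calO\bB_{\dR}\cong\bL\otimes\calO\bB_{\dR}$. See \cite[Theorem 3.8]{LZ}; the period sheaf is completed as in \cite{DLLZ}.
\item The $B$-module $\RH^{\Gamma_k}$ is finite projective, and its fiber at a classical point $x$ is $D_{\dR}(\bL_x)$ \cite[Theorem 3.9]{LZ}.
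\item A finite projective $B_K$-module with a continuous semilinear action of $\Gamma_k$ has a functorial Sen operator (\cite[\S2]{Shi18}, \cite[Proposition 3.2]{Pet}). For $\Fil^0\RH/t$, its characteristic polynomial has constant coefficients \cite[Theorem 1.2]{Shi18}.
\end{itemize}

A \emph{lattice} in $\RH$ is a $\Gamma_k$-stable finite projective $\mathcal B$-submodule $\Lambda$ with $\Lambda[1/t]=\RH$. It gives a lattice $\Lambda_x\subset\bL_x\otimes B_{\dR}$ for each $x\in X(\kbar)$. The kernel of an equivariant surjection from a lattice onto a projective $B_K$-module is again a lattice. We call $\Lambda$ \emph{horizontal} if $\nabla\Lambda\subset\Lambda\otimes\Omega^1_X$.

\begin{lem}\label{lem:shear}
There is a horizontal lattice $\Lambda(\bL)$ whose fiber at every $x$ is $\Lambda(\bL_x)$.
\end{lem}

\begin{proof}
Since the Sen polynomial is constant, the sums of generalized eigenspaces in Definition~\ref{defn:canonical} are direct summands, and the construction can be carried out on $\Fil^0\RH$. The Sen polynomial stays constant at each step.

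The condition $\nabla\Lambda\subset t^{-1}\Lambda\otimes\Omega_X^1$ is also preserved. Indeed, $\nabla$ induces an equivariant linear map $\Lambda/t\to(\Lambda/t)(-1)\otimes\Omega^1_X$. So $t\nabla$ maps the generalized eigenspace of weight $\alpha$ to that of weight $\alpha+1$, and it kills the eigenspaces that are kept. Hence the next lattice $\Lambda'$ satisfies $\nabla\Lambda'\subset\Lambda\otimes\Omega^1_X\subset t^{-1}\Lambda'\otimes\Omega^1_X$. At the end $\Lambda'=\Lambda$, and this lattice is horizontal.
\end{proof}

Let $\Lambda$ be a horizontal lattice. Locally $\calO\bB_{\dR}^+$ is a power series ring over $\bB_{\dR}^+$. So, as in \cite[Theorem 7.2]{Sch}, the horizontal sections of $\Lambda\otimes\calO\bB_{\dR}^+$ form a $\bB_{\dR}^+$-lattice in $\bL\otimes\bB_{\dR}$. Its reduction modulo $t$ is $(\Lambda/t)\otimes\hat\calO_X$, and its fiber at $x$ is $\Lambda_x$. Modifying $\bL\otimes\calO$ along this lattice, we get a horizontal Fargues--Fontaine bundle $\calE(\Lambda)$ on $X_{\C_p}$ with fibers $\calE(\Lambda_x)$.

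\begin{lem}\label{lem:family}
Let $\Lambda$ be a horizontal lattice. Then $\Lambda_n=t^n\Lambda+\mathcal B\cdot\Lambda^{\Gamma_k}$ is a horizontal lattice, and its fiber at $x$ is $(\Lambda_x)_n$.
\end{lem}

\begin{proof}
We use repeatedly that a coherent module with a connection is locally free. Each $\Lambda_n/\Lambda_{n+1}$ is a finite $B_K$-module with a connection. This gives the first assertion by induction.

For the second, we must show that every Galois invariant of $\Lambda_x$ lies in the fiber of $\Lambda^{\Gamma_k}$. The modules $D^i=(t^i\Lambda)^{\Gamma_k}$ form an exhaustive filtration of $\RH^{\Gamma_k}$ by horizontal subbundles. Since $\RH^{\Gamma_k}$ has fibers $D_{\dR}(\bL_x)$, it suffices to show that
\[
 (D^i/D^{i+1})\otimes_BB_K\longrightarrow t^i\Lambda/t^{i+1}\Lambda
\]
is injective on every fiber. This map is horizontal, so it has constant rank and its kernel is a $\Gamma_k$-stable subbundle. Locally on $X$ this subbundle is the graph of a $\Gamma_k$-invariant matrix, so it descends to a subbundle of $D^i/D^{i+1}$. The latter injects into the target. Hence the kernel is zero.
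\end{proof}

\begin{prop}\label{prop:periods}
Let $\Lambda$ be a horizontal lattice.
\begin{enumerate}
\item The dimension of $D(\Lambda_x)$ and the sum of its Frobenius slopes do not depend on $x\in X(\kbar)$.
\item There is a map of vector bundles $\mathcal D\to(\Lambda/t)_{\C_p}$ on $X_{\C_p}$ whose image on the fiber at each $x\in X(\kbar)$ is the $\C_p$-span of the image of $D(\Lambda_x)$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $D_x=D(\Lambda_x)$. Given $x$ and $y$, choose $\mu$ such that all slopes of $\calE(D_x)$ and $\calE(D_y)$ exceed $\mu+c_r$. By Lemmas~\ref{lem:pointwise} and~\ref{lem:family}, for large $n$ the slopes of the horizontal bundle $\calE(\Lambda_n)$ at $x$ are those of $\calE(D_x)$, followed by slopes less than $\mu$. The same holds at $y$. Theorem~\ref{thm:slopes}(1) gives $\dim D_x=\dim D_y$. Theorem~\ref{thm:slopes}(2) gives $\deg\calE(D_x)=\deg\calE(D_y)$, and a subbundle $\calF\subset\calE(\Lambda_n)$ whose fibers are the Harder--Narasimhan steps of this rank and degree. (If the rank is $0$ or $r$, these two conclusions are trivial.) This proves (1).

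For every $z\in X(\kbar)$, the subsheaf $\calE(D_z)$ of $\calE(\Lambda_n)_z$ now has the rank and degree of the step $\calF_z$. So it equals $\calF_z$. The subbundle $\calF|_\infty$ of $(\Lambda_n/t)\otimes\hat\calO_X$ is locally the graph of a matrix with entries in $H^0(U,\hat\calO_X)=\calO(U)$, for affinoids $U\subset X_{\C_p}$ \cite[Proposition 3.23]{Sch2}. Hence it comes from a subbundle $\mathcal D\subset(\Lambda_n/t)_{\C_p}$. The inclusion $\Lambda_n\subset\Lambda$ gives the map in (2).
\end{proof}

\subsection{The main theorem}
Let $V$ and $V'$ be representations of open subgroups of $G_k$. A \emph{period isomorphism} from $V$ to $V'$ is an element
\[
 f\in D\bigl(\Hom(\Lambda(V),\Lambda(V'))\bigr)\subset D_{\pst}(\Hom(V,V'))
\]
that induces an isomorphism $\Lambda(V)\to\Lambda(V')$. Its determinant is a nonzero semistable period of a character, hence a unit of $B_{\st}$. So $f$ is an isomorphism $V\otimes B_{\st}\to V'\otimes B_{\st}$ commuting with an open subgroup of $G_k$. A composite of period isomorphisms is a period isomorphism, because $\varphi$ is multiplicative and $N$ is a derivation.

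\begin{thm}\label{thm:main}
Let $X$ be a geometrically connected rigid analytic variety over $k$, let $\bL$ be a $\Q_p$-local system on $X$, and let $x,y\in X(\kbar)$. Then there is a period isomorphism from $\bL_x$ to $\bL_y$. Moreover, $D_{\pst}(\bL_x)$ and $D_{\pst}(\bL_y)$ have the same dimension and the same sum of Frobenius slopes.
\end{thm}

\begin{proof}
We may enlarge $k$ freely, so assume that $x$ and $y$ are rational. They lie in a connected quasi-compact open subset. By \cite[Theorem 6.1.1]{dJ} they are joined by a chain of connected curves mapping to $X$. Over $\kbar$ this lifts to a chain from $x$ to a conjugate of $y$, that is, to $y$. Normalize the curves, cover them by small affinoids, and enlarge $k$ again. Since both assertions are transitive, we may assume that $X$ is a curve as in the previous subsection.

The second assertion is Proposition~\ref{prop:periods}(1) for the lattice $t^{-n}\Lambda(\bL)$, with $n$ so large that it contains $\RH^{\Gamma_k}$.

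For the first, regard $\bL_x$ as a local system on $X$ pulled back from $k$. By Lemma~\ref{lem:shear}, $\Hom(\bL_x,\bL)$ has a horizontal lattice $\Lambda$ with fibers $\Lambda_z=\Hom(\Lambda(\bL_x),\Lambda(\bL_z))$. Let $\mathcal D$ be as in Proposition~\ref{prop:periods}(2). The determinant is a polynomial map on $\mathcal D$ with analytic coefficients. It is nonzero on the fiber at $x$, because the identity lies in $D(\Lambda_x)$. So it is nonzero on the fiber at $z$ for all but finitely many $z\in X(\kbar)$. The image of $D(\Lambda_z)$ is Zariski dense in its $\C_p$-span. Hence, for such $z$, some element of $D(\Lambda_z)$ is invertible modulo $t$. This element is a period isomorphism from $\bL_x$ to $\bL_z$.

The same argument for $\Hom(\bL,\bL_y)$ gives a period isomorphism from $\bL_z$ to $\bL_y$ for all but finitely many $z$. We choose one $z$ for both and compose.
\end{proof}

\section{Applications}\label{sec:applications}

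We first treat the case in which no string of weights has more than one element.

\begin{thm}\label{thm:inertia}
Let $V$ and $V'$ be $p$-adic representations of $G_k$, and assume that no two weights of $V$ differ by exactly $1$. Then $V$ and $V'$ are, after a finite extension of $k$, fibers of one local system on a geometrically connected rigid analytic variety if and only if they are isomorphic on an open subgroup of inertia. In that case the variety can be taken to be the closed unit disc.
\end{thm}

\begin{proof}
Suppose that $V$ and $V'$ are fibers of one local system. By Shimizu's theorem, applied along a chain of smooth curves, they have the same weights. So $\Lambda(V)=V\otimes B_{\dR}^+$ and $\Lambda(V')=V'\otimes B_{\dR}^+$. Put $U=\Hom(V,V')$ and $D=D(U\otimes B_{\dR}^+)$. By Theorem~\ref{thm:main}, $D$ contains a period isomorphism $f$.

The bundle $\calE(D)$ is a subsheaf of the trivial bundle $U\otimes\calO$. So all Frobenius slopes of $D$ are $\geq0$, and $N$ kills the part $D_0$ of slope zero. The period $\det f$ generates $\Hom(\det V,\det V')\otimes B_{\dR}^+$. So this character has weight zero, and its $D_{\pst}$ has slope zero. The determinant commutes with $\varphi$ and slopes add under products. Therefore $\det f=\det f_0$, where $f_0$ is the component of $f$ in $D_0$.

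Thus the determinant does not vanish identically on $D_0$. Over the completion of $\Q_p^{\mathrm{ur}}$, the space $D_0$ is spanned by its $\varphi$-invariants, and so one of these invariants is invertible. It lies in
\[
 U\otimes\bigl(B_{\st}^{\varphi=1,N=0}\cap B_{\dR}^+\bigr)=U,
\]
and it is fixed by an open subgroup of inertia. This is the required isomorphism.

For the converse, enlarge $k$ so that $V$ and $V'$ are given by actions $\varrho$ and $\varrho'$ on one $\Z_p$-lattice that are trivial modulo $p$ and agree on inertia. Let $A$ be the ring of endomorphisms of this lattice that commute with inertia, with the unramified action of $G_k$ through $\varrho$. Then $\varrho'\varrho^{-1}$ is an unramified cocycle with values in $1+pA$. Let $\mathbb F$ be the residue field of $k$, and put $A_0=(A\otimes W(\overline{\mathbb F}))^{G_k}$. Consider the connected pro-unipotent perfect group
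\[
 \mathcal G(R)=1+pA_0\otimes_{W(\mathbb F)}W(R)
\]
over $\mathbb F$. The map $\alpha\mapsto\varphi(\alpha)\alpha^{-1}$ is a profinite \'etale torsor $\mathcal G\to\mathcal G$ under $1+pA$. By Lang's theorem, our cocycle is the class of the fiber over some $\alpha_1\in\mathcal G(\mathbb F)$. Pulling back along $1+[T](\alpha_1-1)$ gives a torsor on the perfection of $\mathbb A^1_{\mathbb F}$, hence on $\mathbb A^1_{\mathbb F}$, hence on the closed unit disc. The twist of $V$ by this torsor has fiber $V$ at $0$ and fiber $V'$ at $1$.
\end{proof}

\begin{example}
For $a_p\in p\Z_p$, consider the crystalline representation of $G_{\Q_p}$ whose filtered module has the basis $e,\varphi e$, with $\varphi^2e=a_p\varphi e-p^2e$, with jumps $0$ and $2$, and with $\Fil^2=\Q_pe$. These representations are all de Rham with the same weights, so \cite{LZ, Shi18} do not distinguish them. An isomorphism between two of them on an open subgroup of inertia induces an isomorphism of filtered isocrystals. It multiplies $e$ by a scalar $\lambda$ with $\varphi^2\lambda=\lambda$, and so it multiplies $a_p$ by $\varphi(\lambda)/\lambda$. This factor is $\pm1$ if it lies in $\Q_p$. By Theorem~\ref{thm:inertia}, two of these representations can be fibers of one local system on a geometrically connected variety only if their values of $a_p$ agree up to sign.
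\end{example}

Finally, recall that $V$ is \emph{potentially trianguline} if, for some finite extension $E$ of $\Q_p$, the $B_e\otimes E$-module $V\otimes B_e\otimes E$ has a full flag that is stable under an open subgroup of $G_k$. By \cite{Ber08}, this agrees with the definition through $(\varphi,\Gamma)$-modules.

\begin{thm}\label{thm:trianguline}
Let $\bL$ be a $\Q_p$-local system on a geometrically connected rigid analytic variety $X$ over $k$. If $\bL_x$ is potentially trianguline for one $x\in X(\kbar)$, then $\bL_y$ is potentially trianguline for every $y\in X(\kbar)$.
\end{thm}

\begin{proof}
Put $D=D_{\pst}(\Hom(\bL_x,\bL_y))$ and $W=(D\otimes B_{\st})^{\varphi=1,N=0}$. Then $W$ is a submodule of $\Hom(\bL_x,\bL_y)\otimes B_e$, and $W\otimes_{B_e}B_{\st}=D\otimes B_{\st}$. By Theorem~\ref{thm:main}, the image of the evaluation map
\[
 \bL_x\otimes W\longrightarrow\bL_y\otimes B_e
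\]
has full rank. On an open subgroup of $G_k$, the module $W$ comes from a $(\varphi,N)$-module over a finite unramified extension of $\Q_p$. Such a module has a full flag after a finite extension of coefficients. So $\bL_x\otimes W\otimes E$ has a stable full flag when $E$ is large. The saturations of the images of its steps form, after removing repetitions, a stable full flag of $\bL_y\otimes B_e\otimes E$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ber02} L.~Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. \textbf{148} (2002).

\bibitem{Ber08} L.~Berger, \emph{Construction de $(\varphi,\Gamma)$-modules: repr\'esentations $p$-adiques et $B$-paires}, Algebra Number Theory \textbf{2} (2008).

\bibitem{BC} L.~Berger and P.~Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque \textbf{319} (2008).

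\bibitem{CLWYZ} Z.~Chen, R.~Liu, Y.~Wang, J.~Yu and X.~Zhu, \emph{A $p$-adic Riemann--Hilbert correspondence over Robba rings}, arXiv:2610.21065.

\bibitem{dJ} A.~J.~de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES \textbf{82} (1995).

\bibitem{DLLZ} H.~Diao, K.-W.~Lan, R.~Liu and X.~Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. \textbf{36} (2023).

\bibitem{DMY} H.~Diao, Y.~S.~Moon and Z.~Yao, \emph{A $p$-adic monodromy theorem for curves}, arXiv:2609.11106.

\bibitem{DK} V.~Drinfeld and K.~S.~Kedlaya, \emph{Slopes of indecomposable $F$-isocrystals}, Pure Appl. Math. Q. \textbf{13} (2017).

\bibitem{Du} H.~Du, \emph{$p$-adic Hodge theory of de Rham local systems, II: semistable reduction theorem and monodromy}, arXiv:2612.02411.

\bibitem{Dw} B.~Dwork, \emph{On exponents of $p$-adic differential modules}, J. Reine Angew. Math. \textbf{484} (1997).

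\bibitem{DGS} B.~Dwork, G.~Gerotto and F.~Sullivan, \emph{An introduction to $G$-functions}, Ann. of Math. Stud. 133, Princeton University Press, 1994.

\bibitem{FF} L.~Fargues and J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

\bibitem{GW} H.~Gao and Y.~Wang, \emph{Strongly Hodge--Tate local systems are de Rham}, arXiv:2612.36425.

\bibitem{Ked} K.~S.~Kedlaya, \emph{Local and global structure of connections on nonarchimedean curves}, Compos. Math. \textbf{151} (2015), 1096--1156; corrigendum (with A.~Shiho), Compos. Math. \textbf{153} (2017).

\bibitem{KL} K.~S.~Kedlaya and R.~Liu, \emph{Relative $p$-adic Hodge theory: foundations}, Ast\'erisque \textbf{371} (2015).

\bibitem{KM} J.~Kramer-Miller, \emph{The monodromy of unit-root $F$-isocrystals with geometric origin}, arXiv:1812.02803.

\bibitem{LZ} R.~Liu and X.~Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. \textbf{207} (2017).

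\bibitem{Pet} A.~Petrov, \emph{Geometrically irreducible $p$-adic local systems are de Rham up to a twist}, Duke Math. J. \textbf{172} (2023); arXiv:2012.13372.

\bibitem{Sch} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013); corrigendum, \textbf{4} (2016).

\bibitem{Sch2} P.~Scholze, \emph{Perfectoid spaces: a survey}, Current Developments in Mathematics 2012, International Press, 2013.

\bibitem{Sen} S.~Sen, \emph{Continuous cohomology and $p$-adic Galois representations}, Invent. Math. \textbf{62} (1980/81).

\bibitem{Shi18} K.~Shimizu, \emph{Constancy of generalized Hodge--Tate weights of a local system}, Compos. Math. \textbf{154} (2018); arXiv:1710.08888.

\bibitem{Shi22} K.~Shimizu, \emph{A $p$-adic monodromy theorem for de Rham local systems}, Compos. Math. \textbf{158} (2022).

\bibitem{Tsu} N.~Tsuzuki, \emph{Finite local monodromy of overconvergent unit-root $F$-isocrystals on a curve}, Amer. J. Math. \textbf{120} (1998).

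\end{thebibliography}

\end{document}
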